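\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\bG}{\mathbf G}\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Hom}{Hom}

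\begin{document}

\title[Kontsevich--Zorich monodromy of almost every origami]
{Arithmeticity of the Kontsevich--Zorich monodromy of almost every origami}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a connected component of a stratum of translation surfaces of genus
$g\geq3$. We prove that, among its origamis with at most $N$ squares, the
proportion of those whose Kontsevich--Zorich monodromy has finite index in
the full integral symplectic group tends to one as $N\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

A group of integral matrices has either finite or infinite index in the
integral points of its Zariski closure. Sarnak \cite{Sa} calls it
\emph{arithmetic} in the first case and \emph{thin} in the second, and asks
which behaviour is the usual one for monodromy groups. We study this question
for the Kontsevich--Zorich monodromy $\Gamma^{(0)}$ of an origami, or
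square-tiled surface, $(M,\omega)$. This is the group through which the affine
homeomorphisms act on the lattice $H_1^{(0)}(M,\Z)$ of homology classes with
zero period. The closest earlier results are the following.
\begin{itemize}
\item In genus two, $\Gamma^{(0)}$ is always arithmetic by a theorem of
M\"oller \cite[Appendix B]{B+}. Hubert and Matheus \cite{HM} found a Zariski
dense arithmetic example in genus three.
\item Bonnafoux, Kany, Kattler, Matheus, Ni\~no, Sedano-Mendoza, Valdez and
Weitze-Schmith\"usen \cite{B+} obtained eight one-parameter families of such
examples in $\cH(4)$, and finitely many examples in $\cH(6)$. Gong and Sanchez
\cite{GS} gave another one in genus four.
\item Kany and Matheus \cite{KM} obtained infinite families in $\cH(2g-2)$ for
$g=4,5,6$. They asked whether the monodromy of a typical origami is
arithmetic. Its Zariski density is known \cite[Theorem 5.4.7]{Fi}.
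\end{itemize}

We say that an origami is \emph{$\Sp$-arithmetic} if $\Gamma^{(0)}$ has finite
index in $\Sp(H_1^{(0)}(M,\Z))$, that is, if $\Gamma^{(0)}$ is arithmetic with
the largest possible Zariski closure. The above examples of genus at least
three have density zero in their strata. We show that $\Sp$-arithmetic origamis
have density one, in every genus and for all orders of the zeros.

\begin{theorem}\label{t.A}
Let $\cC$ be a connected component of a stratum of translation surfaces of
genus $g\geq3$. Then
\[
\lim_{N\to\infty}
\frac{\#\{\text{$\Sp$-arithmetic origamis in $\cC$ with at most $N$ squares}\}}
{\#\{\text{origamis in $\cC$ with at most $N$ squares}\}}=1 .
\]
\end{theorem}

Reduced origamis, whose relative periods generate $\Z+i\Z$, form a positive
proportion of all origamis. So the theorem also holds when only these are
counted. Unlike the positive proportion statement for $\cH(4)$ in \cite{B+}, it
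does not depend on a conjectural classification of $\SL(2,\Z)$-orbits. It
answers the question of Kany and Matheus in the sense of density. They use the
word ``typical'' in the stronger sense of \cite{Fi}, where the exceptions must
lie in finitely many proper orbit closures, and we do not prove that version.

The proof starts from explicit examples, which exist for every large number of
squares.

\begin{theorem}\label{t.B}
Let $g\geq3$ and $N\geq150g^3$. Every connected component of $\cH(2g-2)$
contains a reduced $\Sp$-arithmetic origami with exactly $N$ squares.
\end{theorem}

\textbf{Structure of this article.} Section~\ref{s.prelim} contains an
arithmeticity criterion, the facts we need about strata, and an outline of the
argument. Theorem~\ref{t.B} is proved in Section~\ref{s.minimal}. In
Section~\ref{s.families} we deform these examples into families of positive
density in all strata. Section~\ref{s.density} provides the counting tools, and
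Section~\ref{s.proof} completes the proof of Theorem~\ref{t.A}. No computer
calculations are used.

\section{Preliminaries}\label{s.prelim}

Throughout, $g\geq3$, $n=g-1$, and $\Omega$ is the intersection form.

\subsection{Kontsevich--Zorich monodromy of rational surfaces}

A translation surface $\cO=(M,\omega)$ is an \emph{origami} if its periods
relative to the zeros of $\omega$ lie in $\Z+i\Z$. Its number of squares is its
area. We call $\cO$ \emph{rational} if these periods lie in $\Q+i\Q$. In that
case
\[
V=H_1^{(0)}(M,\Q)=\Big\{x\in H_1(M,\Q):\int_x\omega=0\Big\}
\]
is a symplectic subspace of dimension $2n$. Let $P\colon H_1(M,\Q)\to V$ be the
$\Omega$-orthogonal projection, and let $\Gamma^{(0)}\subset\Sp(V)$ be the image
of the group of orientation-preserving affine homeomorphisms.
$\Sp$-arithmeticity makes sense for rational surfaces, and it is invariant
under $\GL^+(2,\Q)$.

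\subsection{Lagrangian directions and multitwists}

We identify $\Sym^2V$ with $\mathfrak{sp}(V)$ by letting $x^2$ act as
$y\mapsto\Omega(y,x)x$. A rational direction $\theta$ decomposes a rational
surface into cylinders. Denote their areas by $\alpha_i$, their circumferences
by $w_i$, and their core curves, oriented by $\theta$, by $\eta_i$. The
$\eta_i$ span an isotropic subspace $\Lambda_\theta\subset H_1(M,\Q)$. The class
$\sum(\alpha_i/w_i)\eta_i$ is Poincar\'e dual to a real combination of
$\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, so
\begin{equation}\label{e.flux}
\sum_i\frac{\alpha_i}{w_i}\,P\eta_i=0 .
\end{equation}
Hence $P\Lambda_\theta$ is the hyperplane
$\Lambda_\theta^0=\Lambda_\theta\cap V$ of $\Lambda_\theta$. Put
\begin{equation}\label{e.q}
q_\theta=\sum_i\frac{\alpha_i}{w_i^2}\,(P\eta_i)^2\in\Sym^2\Lambda^0_\theta .
\end{equation}
The coefficients are the moduli of the cylinders. So an affine multitwist in
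direction $\theta$ acts on $V$ as $1+tq_\theta$ with $t\in\Q^\times$. As the
moduli are positive, the endomorphism $q_\theta$ has image $\Lambda_\theta^0$.

Following Forni \cite{Fo}, we call $\theta$ \emph{Lagrangian} if
$\dim\Lambda_\theta=g$. Then $\Lambda^0_\theta$ is Lagrangian in $V$. Two
Lagrangian directions are \emph{transverse} if
$\Lambda_\theta\cap\Lambda_{\theta'}=0$.

\begin{remark}\label{r.transverse}
On an $\Sp$-arithmetic surface, every Lagrangian direction $\theta$ has a
transverse one. Indeed, Zariski density gives an affine map $f$ with
$f\Lambda_\theta^0\cap\Lambda_\theta^0=0$. Its derivative sends $\theta$ to a
different direction $\theta'$, and a class in
$\Lambda_\theta\cap\Lambda_{\theta'}$ has period zero, hence vanishes.
\end{remark}

\subsection{Zariski density and arithmeticity}

We use the following form of the criterion of Singh and Venkataramana
\cite{SV}.

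\begin{theorem}[{\cite[Lemma 1]{BDN}}]\label{t.SV}
Let $\Omega$ be a symplectic form on $\Q^{2n}$, $n\geq2$, which is integral on
$\Z^{2n}$. A Zariski dense subgroup of $\Sp_\Omega(\Z)$ has finite index if it
contains transvections along two linearly independent, $\Omega$-orthogonal
vectors.
\end{theorem}

We also use Deligne's theorem that, for a smooth projective family over a
smooth algebraic base, the identity component of the Zariski closure of the
monodromy is semisimple \cite[\S4.2]{De}. It applies to $\Gamma^{(0)}$ because
a rational surface generates a Teichm\"uller curve.

\begin{lemma}\label{l.criterion}
Suppose that a rational surface has Lagrangian directions
$\theta_1,\dots,\theta_k$ with the same space $\Lambda^0=\Lambda^0_{\theta_i}$.
Let $\mathfrak u$ be the $\Q$-span of the $q_{\theta_i}$, and assume that
\begin{enumerate}
\item $\mathfrak u$ contains the squares of two independent vectors
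$m,m'\in\Lambda^0$;
\item there is no decomposition $\Lambda^0_\C=E_1\oplus E_2$ into non-zero
subspaces with $\mathfrak u\subset\Sym^2E_1\oplus\Sym^2E_2$.
\end{enumerate}
Then the surface is $\Sp$-arithmetic. This applies in particular if
$\mathfrak u=\Sym^2\Lambda^0$.
\end{lemma}

\begin{proof}
The product of any two endomorphisms in $\mathfrak u$ is zero. So for every
$u\in\mathfrak u$ there is $t\neq0$ with $1+tu\in\Gamma^{(0)}$. By (1) and
Theorem~\ref{t.SV}, it suffices to prove Zariski density.

Let $\mathfrak g\supset\mathfrak u$ be the complex Lie algebra of the Zariski
closure. By Deligne's theorem $V_\C$ is a sum of irreducible
$\mathfrak g$-modules. Choose one, $V_1$, on which $m^2$ is non-zero. It
contains $m$ and a vector not orthogonal to $m$, so it is symplectic by
irreducibility. With $V_2=V_1^\perp$ we get
$\mathfrak g\subset\Sym^2V_1\oplus\Sym^2V_2$. The image $\Lambda^0_\C$ of
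$q_{\theta_1}$ is therefore the sum of the spaces $E_i=\Lambda^0_\C\cap V_i$,
and $\mathfrak u\subset\Sym^2E_1\oplus\Sym^2E_2$. By (2), $V_1$ contains the
Lagrangian $\Lambda_\C^0$. Thus $V_1=V_\C$.

The orbit of $m$ under the identity component is now an irreducible variety
contained in no hyperplane. We can therefore choose in it, one vector at a
time, a basis $x_1,\dots,x_{2n}$ with $\Omega(x_i,x_j)\ne0$ for $i\neq j$. All
$x_i^2$ lie in $\mathfrak g$, and $[x_i^2,x_j^2]$ is a non-zero multiple of
$x_ix_j$. Hence $\mathfrak g=\Sym^2V_\C$.
\end{proof}

\subsection{Period coordinates and the monodromy of a stratum}\label{ss.periods}

Fix a component $\cC$ of a stratum, of complex dimension $d$, and let $\Sigma$
be the set of zeros. Let $\cT$ be a connected component of the space of marked
translation surfaces over $\cC$. Let $\Mod$ be the group of mapping classes
which fix $\Sigma$ pointwise and preserve $\cT$. Then $\cT/\Mod$ is a finite
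cover of $\cC$. Put
\[
H=H^1(M,\Sigma;\Z)\cong H_1(M\setminus\Sigma,\Z).
\]
Write $x\mapsto\bar x$ for the projection onto $\bar H=H_1(M,\Z)$, and $R$ for
its kernel. We pull $\Omega$ back to $H$. The classes
$(a,b)=(\operatorname{Re}\omega,\operatorname{Im}\omega)\in H_\R^2$ are local
coordinates on $\cT$, the area is $\Omega(a,b)$, and origamis are the integral
points. We denote a surface by $(a,b)$ when the chart is clear.

Consider a rational surface $(a_*,b)$. Its horizontal cylinders have heights
$h_i$ and cores $\gamma_i\in H$, and $b=\sum h_i\gamma_i$. Let $W\subset H_\R$
be the open convex cone of classes which are positive on all horizontal saddle
connections. Varying lengths and twists gives a continuous family of surfaces
$(a,b)\in\cT$, $a\in W$, with the same horizontal cylinder diagram. The
circumferences are $w_i(a)=\Omega(a,\gamma_i)$. Adding $w_i(a)\gamma_i$ to $a$
only changes the marking, by a Dehn twist about $\gamma_i$. In particular this
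twist belongs to $\Mod$.

The group $\Mod$ acts on $H$ through the algebraic group
$\bG\cong\Hom(\bar H,R)\rtimes\Sp(\bar H)$ of automorphisms which preserve
$\Omega$ and fix $R$ pointwise. For a prime $p$ put $H_p=H\otimes\Z_p$, and
give $\hH=\prod_pH_p$ its Haar probability measure. Let $\widehat G$ be the
closure of the image of $\Mod$ in $\bG(\widehat\Z)$. Much more precise results
than the next lemma are known \cite{AMY,GR}, but it has a short proof.

\begin{lemma}\label{l.open}
The group $\widehat G$ contains a product $K=\prod_pK_p$, where $K_p$ is an
open subgroup of $\bG(\Z_p)$, equal to $\bG(\Z_p)$ for all but finitely many
$p$.
\end{lemma}

\begin{proof}
The group $\bG(\C)$ is connected and simply connected. For such a group, a
finitely generated Zariski dense subgroup of $\bG(\Z)$ has open closure in
$\bG(\widehat\Z)$ \cite[Theorem 5.4]{No}.

In a small product chart take rational surfaces $(a,b_1),\dots,(a,b_d)$ such
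that the $b_k$ span $H_\Q$. They have the same vertical cores. These and all
their horizontal cores span $H_\Q$, and they form a connected graph under the
relation $\Omega(x,y)\neq0$. The Lie algebra of the Zariski closure of the
group generated by their Dehn twists contains $x^2$ for each core $x$. Using
\[
[z^2,xy]=\pm2\big(\Omega(z,y)\,xz+\Omega(z,x)\,yz\big)
\]
and induction on the distance in the graph, we see that it contains $xz$ for
all cores $x,z$. These elements span the Lie algebra of $\bG$.
\end{proof}

We fix such a $K$. By Witt's theorem, and by using $\Hom(\bar H,R)$ to adjust
components in $R$, the group $\bG(\Q_p)$ is transitive on $\{b:\bar b\neq0\}$
and on each level set $\{(a,b):\Omega(a,b)=c\}$ with $c\neq0$. Orbit maps are
submersions, which gives the first of the following facts. The second is
standard, and the third follows from the first two.
\begin{itemize}
\item[(O1)] The $K_p$-orbits in each of these sets are relatively open.
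\item[(O2)] $\bG(\Z_p)$ is transitive on $\{b\in H_p:\bar b\text{ is primitive}\}$.
\item[(O3)] If $b\in H$ and $\bar b\ne0$, then $Kb$ has positive measure in $\hH$.
\end{itemize}

\subsection{Frame for the proof of Theorem~\ref{t.A}}

We proceed as follows.
\begin{itemize}
\item We construct one $\Sp$-arithmetic surface with a Lagrangian direction
$\theta$. Its arithmeticity passes to all nearby rational surfaces whose
periods vanish on $\Lambda^0_\theta$.
\item This locus has positive codimension, but integral shears carry a
positive proportion of all origamis into it.
\item A second moment estimate upgrades positive proportion to density one,
among origamis whose periods satisfy suitable congruence conditions.
\item We show that the congruence conditions reached in this way cover almost
all of $\hH^2$.
\end{itemize}

\section{Arithmeticity of Kontsevich--Zorich monodromies in $\cH(2g-2)$}
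\label{s.minimal}

\subsection{The three families}

Let $N\geq150g^3$ and write $N=5nB+\rho$ with $0\leq\rho<5n$, so that
$B>30n^2$. The vectors $f_1=(5n,-1)$ and $f_2=(\rho,B)$ span a lattice
$\Delta\subset\Z^2$ of index $N$. For $1\leq j\leq n$ put $v_j=(1,j-1)$ and
$x_j(\theta)=\det(v_j,\theta)$. We will use the five primitive vectors
\[
\Theta=\{f_2,\ f_2\pm f_1,\ 2f_2\pm f_1\}
\]
of $\Delta$. If $\theta=sf_1+tf_2\in\Theta$, then $|x_j(\theta)-tB|\leq15n^2$.
Hence
\begin{equation}\label{e.small}
x_j(\theta)>0\quad\text{and}\quad
2\sum_jx_j(\theta)\leq4nB+30n^3<N\qquad(\theta\in\Theta).
\end{equation}

Let $\sigma$ be one of the following involutions of $\{1,\dots,2n\}$, the last
one only if $g\geq4$:
\begin{gather*}
\sigma_{hyp}(i)=2n+1-i,\qquad\sigma_{odd}=(1\,2)(3\,4)\cdots(2n-1\ 2n),\\
\sigma_{even}=(1\,4)(2\,3)(5\,6)\cdots(2n-1\ 2n).
\end{gather*}
In the torus $\R^2/\Delta$ draw a polygonal path starting at $0$, with
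consecutive edges $e_1,\dots,e_{2n}$, such that the two edges in the $j$-th
orbit of $\sigma$ have vector $v_j$. For $\theta\in\Theta$, the closed geodesics
of direction $\theta$ are the fibres of $z\mapsto\det(z,\theta)\bmod N$. By
\eqref{e.small} this map is injective on the path, so the path is embedded.

Cut the torus along the path and, for every $i$, glue the upper side of $e_i$
to the lower side of $e_{\sigma(i)}$ by translation. This gives an origami
$\cO_{\sigma,N}$ with $N$ squares.

\begin{lemma}\label{l.components}
The origamis $\cO_{\sigma,N}$ are reduced, lie in $\cH(2g-2)$, and represent
all its connected components.
\end{lemma}

\begin{proof}
By \cite{KZ} these components are the hyperelliptic one, a non-hyperelliptic
one of odd spin parity and, for $g\geq4$, a non-hyperelliptic one of even
parity. The parity is the Arf invariant of a quadratic refinement $\Phi$ of the
intersection form modulo $2$, and $\Phi=1$ on cores of cylinders.

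Move each $v_j$ linearly to $\varepsilon f_1$, where $2n\varepsilon<1$. The
strict inequalities \eqref{e.small} for $\theta=f_2$ persist, so the surface
varies continuously with constant cone angles. After a linear map we obtain a
square with its vertical sides identified. Its top and bottom are each divided
into intervals $1,\dots,2n,0$, and the bottom interval $i$ is glued to the top
interval $\sigma(i)$, where $\sigma(0)=0$.

Let $\gamma$ be the horizontal core. Let $c_i$ be the closed geodesic which
joins, inside the square, the midpoints of the bottom interval $i$ and the top
interval $\sigma(i)$. Modulo $2$, the classes $\gamma,c_0$ span a plane of Arf
invariant $1$. The classes $y_i=c_i+c_0$, $1\leq i\leq 2n$, are orthogonal to
it, and
\[
\Phi\Big(\sum\xi_iy_i\Big)=\sum_{i<k,\ \sigma(i)>\sigma(k)}\xi_i\xi_k .
\]
In all three cases this is an orthogonal sum of forms $\sum_{i<k}\xi_i\xi_k$,
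each in an even number of variables, and so it is non-degenerate. The genus is
therefore at least $n+1$. The Euler characteristic is the number of vertices
minus $2n+1$. So there is exactly one vertex and the genus is $g$. The periods
$v_1,v_2$ of $\cO_{\sigma,N}$ generate $\Z^2$, so it is reduced.

The form $\sum_{i<k}\xi_i\xi_k$ has Arf invariant $0$ in two variables and $1$
in four variables. Thus $\sigma_{odd}$ gives odd parity and $\sigma_{even}$
gives even parity. An involution with derivative $-1$ fixes the zero, two
points inside the horizontal cylinder, and the midpoints of those horizontal
saddle connections that it preserves. It has $2g+2$ fixed points exactly when
it preserves all $2n+1$ of them. Such an involution exists if and only if their
cyclic orders on the top and the bottom are opposite, that is, if and only if
$\sigma=\sigma_{hyp}$.
\end{proof}

\subsection{Arithmeticity for the three families}

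Theorem~\ref{t.B} follows from Lemma~\ref{l.components} and the next statement.

\begin{proposition}\label{p.seed}
The origami $\cO_{\sigma,N}$ is $\Sp$-arithmetic, and the directions in
$\Theta$ are Lagrangian.
\end{proposition}

\begin{proof}
The torus cut along the path is a one-holed torus, with first homology
$\Delta$. This gives a map $\iota\colon\Delta\to H_1(\cO_{\sigma,N},\Z)$.

Let $\theta\in\Theta$ and $x_j=x_j(\theta)$. The leaves of direction $\theta$
which miss the path form a cylinder of area $N-2\sum x_j$ with core
$\iota(\theta)$. The leaves through the two edges with vector $v_j$ join into a
cylinder of area $2x_j$ and period $2\theta$. Its core consists of two arcs in
the one-holed torus, each joining the two copies of the midpoint of an edge.
Closing either arc by a fixed boundary arc gives a loop of class $\theta$. So
this core has class $2\iota(\theta)+z_j$, where $z_j\in V$ \emph{does not
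depend on $\theta$}.

There is only one zero, so each of these $g$ cylinders is crossed by a closed
saddle connection which misses the other cores. The cores are therefore
independent. Thus $\theta$ is Lagrangian, and $z_1,\dots,z_n$ is a basis of
$\Lambda^0_\theta$. For $\theta\in\Q^2$ define
\[
m(\theta)=\sum_jx_j(\theta)z_j,\qquad D(\theta)=\frac12\sum_jx_j(\theta)z_j^2 .
\]
For $\theta\in\Theta$ and $m=m(\theta)$, equation \eqref{e.flux} gives
$P\iota(\theta)=-m/N$, and \eqref{e.q} becomes
\[
|\theta|^2q_\theta=\Big(N-2\sum_jx_j\Big)\frac{m^2}{N^2}
+\sum_j\frac{x_j}2\Big(z_j-\frac{2m}N\Big)^2
=D(\theta)-\frac{m(\theta)^2}{N}.
\]
A polynomial of degree at most two without constant term which vanishes at
$(0,1)$, $(\pm1,1)$ and $(\pm1,2)$ is zero. Hence the span $\mathfrak u$ of
the five forms $q_\theta$ contains all coefficients of the polynomial map
$D-m^2/N$. So it contains $D(\theta)$ and $m(\theta)^2$ for every
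$\theta\in\Q^2$.

We check the hypotheses of Lemma~\ref{l.criterion}. The map $m$ is injective
because $v_1,v_2$ are independent, which gives (1). Suppose that
$\mathfrak u\subset\Sym^2E_1\oplus\Sym^2E_2$, and take $\theta\ne\theta'$ in
$\Theta$. View $D(\theta)$ and $D(\theta')$ as maps
$(\Lambda^0)^*\to\Lambda^0$. Then $D(\theta')D(\theta)^{-1}$ preserves $E_1$
and $E_2$. Its eigenvectors are the $z_j$, and the eigenvalues
$x_j(\theta')/x_j(\theta)$ are distinct because no two $v_j$ are parallel. So
each $E_i$ is spanned by some of the $z_j$. Since $m(\theta)^2\in\mathfrak u$,
the vector $m(\theta)$ lies in $E_1$ or in $E_2$. All its coordinates are
non-zero, so the other space is zero. This proves (2).
\end{proof}

\section{Arithmeticity of families of origamis in arbitrary strata}
\label{s.families}

\subsection{Deformations which preserve arithmeticity}

In the next statement the zeros are allowed to split.

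\begin{proposition}\label{p.stable}
Let $\cO$ be an $\Sp$-arithmetic rational surface with a Lagrangian direction
$\theta$. Then $\cO$ has a neighbourhood in the bundle of abelian differentials
over Teichm\"uller space with the following property. Every rational surface
$\cO'$ in it whose periods vanish on $\Lambda^0_\theta$ is $\Sp$-arithmetic,
and has a direction whose cores span $\Lambda_\theta$.
\end{proposition}

\begin{proof}
Put $\Lambda^0=\Lambda^0_\theta$. The stabilizer of $\Lambda^0$ in
$\Gamma^{(0)}$ induces on $\Lambda^0$ a group containing an arithmetic subgroup
of $\SL(\Lambda^0)$. As $n\geq2$, it acts irreducibly on $\Sym^2\Lambda^0$. An
affine map $f$ sends $q_\theta$ to a positive multiple of $q_{Df(\theta)}$. So
there are Lagrangian directions $\theta_1=\theta,\dots,\theta_k$ with
$\Lambda^0_{\theta_i}=\Lambda^0$ whose forms $q_{\theta_i}$ span
$\Sym^2\Lambda^0$.

Let $\cO'=(M',\omega')$ tend to $\cO$ through rational surfaces whose periods
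vanish on $\Lambda^0$, and fix $i$. Closed subcylinders avoiding the zeros
persist under small deformations. So the cylinders of direction $\theta_i$
persist on $\cO'$, and their areas and circumferences converge to the original
ones. They have a common rational direction $\theta_i'$, because
$\Lambda_{\theta_i}/\Lambda^0$ is one-dimensional.

There may be further cylinders in direction $\theta'_i$, with total area
tending to zero. Their cores lie in the complement of $g$ disjoint independent
curves which span $\Lambda_{\theta_i}$. This complement is a sphere with $2g$
holes, so the classes of these cores lie in a fixed finite subset of
$\Lambda_{\theta_i}$. They have non-zero $\omega'$-period, so they are not in
$\Lambda^0$. Their circumferences are therefore bounded away from zero, and
their contribution to \eqref{e.q} tends to zero.

Thus $\Lambda_{\theta'_i}=\Lambda_{\theta_i}$ and
$\Lambda^0_{\theta_i'}=\Lambda^0$. Since $P$ depends continuously on the
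periods, $q_{\theta_i'}\to q_{\theta_i}$. For $\cO'$ close to $\cO$ the forms
$q_{\theta'_i}$ span $\Sym^2\Lambda^0$, and Lemma~\ref{l.criterion} applies.
\end{proof}

\begin{corollary}\label{c.seed}
Every component $\cC$ contains an $\Sp$-arithmetic origami whose horizontal
direction is Lagrangian.
\end{corollary}

\begin{proof}
By \cite[\S\S4--5]{KZ} there is a component of $\cH(2g-2)$ each of whose
surfaces can be deformed into $\cC$ by breaking up the zero. This surgery is
local and arbitrarily small, and it preserves the absolute periods. Apply it to
a suitable $\cO_{\sigma,N}$, and perturb the relative periods to make them
rational. Now use Propositions~\ref{p.seed} and~\ref{p.stable}, and act by
$\GL^+(2,\Q)$.
\end{proof}

\subsection{Twisting horizontal cylinders}

We call a Borel set $A\subset\hH$ \emph{approximable} if for every
$\varepsilon>0$ there is a finite union $A'$ of residue classes such that
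$A\triangle A'$ has measure less than $\varepsilon$ and meets $H$ in a set of
upper density less than $\varepsilon$. In that case the points $(a/r,a)$ with
$a\in H\cap A$ equidistribute in $H_\R\times A$ as $r\to\infty$.

\begin{definition}\label{d.family}
Let $(a_*,b)\in\cT$ be a rational surface with $b\in H$, and let $W$ be its
cone from Section~\ref{ss.periods}. Let $U\ni a_*$ be an open convex cone whose
closure lies in $W\cup\{0\}$, and let $A$ be approximable. The
\emph{horizontal family} $\cG(b,U,A)$ consists of all $\Mod$-translates of the
origamis $(a,b)$ with $a\in H\cap U\cap A$.

We call $(a_*,b)$ \emph{admissible} if it is $\Sp$-arithmetic and its
horizontal and vertical directions are Lagrangian and transverse. Writing
$\Lambda$ for the vertical Lagrangian, we then put
\[
Y=\{a\in H:\bar a\in\Lambda+\Q\bar b\},\qquad Y_p=Y\otimes\Z_p,\qquad
\widehat Y=\prod_pY_p .
\]
\end{definition}

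The next proof uses the fact that a shear twists cylinders of coprime
circumferences independently. This is familiar from the work of Hubert and
Leli\`evre \cite{HL} on $\cH(2)$.

\begin{proposition}\label{p.twist}
Let $(a_*,b)$ be admissible. There is a horizontal family $\cG(b,U,A)$ of
$\Sp$-arithmetic origamis such that
\begin{enumerate}
\item $A=\prod A_p$, where $A_p$ is open in $H_p$ and its complement has
measure $O(p^{-2})$;
\item $A_p$ contains every point of $Y_p$ at which none of the linear forms
$w_i$ vanishes.
\end{enumerate}
\end{proposition}

\begin{proof}
Group the horizontal cylinders according to the class $\bar\gamma_i$. For a
group $J$, put $b_J=\sum_{i\in J}h_i\gamma_i$ and let $w_J$ be the common
circumference form. Then $b=\sum b_J$. No two forms $w_J$ are proportional,
since the classes $\bar\gamma_i$ are primitive and have positive period. The
$\bar b_J$ span a complement of $\Lambda$. So there are rational linear forms
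$t_J$ on $H_\Q$, vanishing on $Y$, such that
\[
a^\flat=a+\sum_Jt_J(a)b_J\in Y_\Q\qquad\text{for all }a\in H_\Q .
\]
The periods $(a^\flat,b)$ vanish on $\Lambda^0=\Lambda\cap\bar b^\perp$, and
$a_*^\flat=a_*$. By Proposition~\ref{p.stable} and horizontal rescaling,
$(a^\flat,b)$ is $\Sp$-arithmetic for all rational $a$ in a narrow cone $U$
around $a_*$.

Let $A_p$ be the set of $a\in H_p$ such that, for all $J$ and $J'$,
\[
w_J(a)\neq0,\qquad t_J(a)\in\Z_p,\qquad
t_J(a)-t_{J'}(a)\in w_J(a)\Z_p+w_{J'}(a)\Z_p .
\]
This set is open, its boundary has measure zero, and it satisfies (2). For
large $p$, a point with all $w_J\ne0$ can fail to be in $A_p$ only if $p$
divides two of the $w_J$. This gives (1). The number of $a\in H$ with
$|a|\leq r$ at which two of the $w_J$ are non-zero multiples of $p$ is
$O(r^d/p^2)$, uniformly in $p$. Hence $A=\prod A_p$ is approximable.

Let $a\in H\cap U\cap A$. By the Chinese remainder theorem there are integers
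$k$ and $k_J$ with $k=t_J(a)+k_Jw_J(a)$ for all $J$. Since
$w_J(a)=w_J(a^\flat)$, we get
\[
a+kb=a^\flat+\sum_J\sum_{i\in J}k_Jh_i\,w_i(a^\flat)\gamma_i .
\]
So the shear $(a+kb,b)$ of $(a,b)$ differs from $(a^\flat,b)$ only by Dehn
twists. Therefore $(a,b)$ is $\Sp$-arithmetic.
\end{proof}

\section{Densities of invariant sets of origamis}\label{s.density}

Delecroix, Goujard, Zograf and Zorich \cite{DGZZ}, adapting an argument of
Mirzakhani, combined weak limits with Moore's theorem to show that the
horizontal and vertical cylinder diagrams of an origami are asymptotically
independent. We use their idea, but we keep track of congruences and consider
many directions at once.

\subsection{Limit densities}

Let $\cX=\cT\times\hH^2$, and let $\nu$ be the product of Lebesgue measure in
period coordinates and Haar measure. The groups $\Mod$ and $\SL(2,\Z)$ act
diagonally on $\cX$. These actions commute and preserve $\nu$. For a set $\cS$
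of origamis in $\cT$ put
\[
\mu_r^{\cS}=r^{-2d}\sum_{\cO\in\cS}\delta_{(\cO/r,\ a(\cO),\ b(\cO))} .
\]
For the set of all origamis, these measures converge vaguely to $\nu$ as
$r\to\infty$. Moreover, the number of origamis with at most $N$ squares in
$\cT/\Mod$ is asymptotic to $N^d$ times the finite volume of the locus of area
at most one \cite{EO}. Consequently no mass escapes to infinity in the parts of
$\cX/\Mod$ of bounded area.

Fix a sequence $r_k\to\infty$ and a non-principal ultrafilter on its indices.
Along this ultrafilter, $\mu_r^{\cS}$ converges to $F_{\cS}\,\nu$ for a
function $0\leq F_\cS\leq1$. Here $\cS$ may depend on $r$. The assignment
$\cS\mapsto F_\cS$ is equivariant, and it preserves linear inequalities between
indicator functions.

Let $\cN$ be the set of origamis in $\cT$ which are not $\Sp$-arithmetic, and
put $\varphi=F_\cN$. The sequence $(r_k)$ is arbitrary and no mass escapes, so
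\emph{Theorem~\ref{t.A} follows once we show that $\varphi=0$ almost
everywhere.}

\begin{lemma}\label{l.ergodic}
The function $\varphi$ depends on the point of $\cT$ only through its area
$\alpha$. It can be represented by a Borel function $\varphi(\alpha,a,b)$ on
$\R_+\times\hH^2$ which is invariant under $\widehat G$ everywhere and under
$\SL(2,\Z)$ almost everywhere.
\end{lemma}

\begin{proof}
The set $\cN$, and hence $\varphi$, is invariant under $\Mod$ and $\SL(2,\Z)$.
Average $\varphi$ over a residue class modulo $\ell$ in $\hH^2$. The resulting
function on $\cT$ is invariant under the principal congruence subgroup
$\Gamma(\ell)\subset\SL(2,\Z)$ and under a finite index subgroup of $\Mod$. So
it descends to a connected finite cover of $\cC$.

The Teichm\"uller flow is ergodic on each level set of the area in such a
cover. This is the Masur--Veech theorem; its proof by Hopf's argument uses only
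finiteness of the measure, the local product structure and connectedness, see
\cite[\S4]{FM}. By Moore's theorem $\Gamma(\ell)$ is ergodic as well. So every
such average is a function of the area, and the same then holds for $\varphi$.
Invariance under $\Mod$ extends to $\widehat G$ by continuity in $L^1_{loc}$,
and averaging over $\widehat G$ makes it hold everywhere.
\end{proof}

\subsection{Horizontal families}

In this subsection $\cG=\cG(b_0,U,A)$ is any horizontal family.

\begin{lemma}\label{l.push}
Let $\chi\geq0$ be a $\widehat G$-invariant Borel function on
$\R_+\times\hH^2$. If $\chi F_\cG=0$ almost everywhere on $\cX$, then
$\chi(\alpha,a,b_0)=0$ for almost every $(\alpha,a)\in\R_+\times A$.
\end{lemma}

\begin{proof}
On $U$, the area and the circumferences are comparable to $|a|$. So twists are
bounded by a constant times circumferences, and the map $a\mapsto(a,b_0)$ from
$U$ to $\cT/\Mod$ has fibres of bounded size. Push $\mu_r^\cG$ forward from
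$\cX/\Mod$ to $\R_+\times(\hH^2/\widehat G)$. The result is at least a positive
constant times
\[
r^{-2d}\sum_{a\in H\cap U\cap A}\delta_{(\Omega(a/r^2,\,b_0),\ [a,b_0])}.
\]
As $A$ is approximable, this tends to a positive multiple of the image of
$\alpha^{d-1}d\alpha\,da$ on $\R_+\times A$. No mass escapes, so the
push-forward of $F_\cG\nu$ dominates a positive multiple of that image. Now
integrate $\chi$.
\end{proof}

Let $v\in\SL(2,\Z)$ act by $(a,b)\mapsto(a,a+b)$, and put $\cG_j=v^{-j}\cG$.

\begin{lemma}\label{l.indep}
For $i\neq j$ we have $F_{\cG_i\cap\cG_j}=F_{\cG_i}F_{\cG_j}$ almost
everywhere.
\end{lemma}

\begin{proof}
\textbf{Step (A).} Let $Q\subset\cT$ be a compact cube in period coordinates
over which some triangulation by saddle connections persists. Divide $Q$ into
cubes of side $\delta$. Call two origamis in $rQ$ \emph{equivalent} if they lie
in the same dilated $\delta$-cube, have the same $b$, and have the same $a$
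modulo $\ell$. We claim that for every $\varepsilon>0$ there are $\delta$ and
$\ell$ such that, for large $r$, the set $\cG\cap rQ$ differs from a union of
equivalence classes in $O(\varepsilon r^{2d})$ points. The implied constant
depends only on $Q$ and $\cG$.

Choose $A'$, defined modulo $\ell$, as in the definition of an approximable
set. Let $U'$ be the set of $a\in U$ at distance more than $\varepsilon|a|$
from $\partial U$. Suppose that $\cO=f\cdot(a_0,b_0)\in rQ$, with $f\in\Mod$
and $a_0\in U'\cap A'$, and let $\cO'$ be equivalent to $\cO$. Then
$f^{-1}\cO'$ has periods $(a_0',b_0)$ with $a_0'\equiv a_0\bmod\ell$.

The piecewise affine map $\cO\to\cO'$ given by the triangulation has derivative
$1+O(\delta)$. So it changes the period of any saddle connection by at most
$O(\delta)$ times its length. The group $H_1(M,\Sigma;\Z)$ is generated by the
horizontal saddle connections of $(a_0,b_0)$ together with one fixed crossing
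saddle connection in each horizontal cylinder. These have length $O(|a_0|)$.
Therefore
\[
|a_0'-a_0|=O(\delta|a_0|),\qquad\text{uniformly in }f .
\]
For small $\delta$ the segment from $a_0$ to $a_0'$ lies in $U$. By uniqueness
of lifts of paths to $\cT$, the surface $f^{-1}\cO'$ is the member
$(a'_0,b_0)$ of the family parametrized by $W$, and $a_0'\in U\cap A'$.

Consider the union of the equivalence classes of all such $\cO$. It differs
from $\cG\cap rQ$ only in translates of surfaces $(a_0,b_0)$ with $a_0\in U$
and with $a_0\notin U'$ or $a_0\in A\triangle A'$. These surfaces have area
$O(r^2)$, so $|a_0|=O(r^2)$, and there are $O(\varepsilon r^{2d})$ of them. By
proper discontinuity each has boundedly many translates in $rQ$. This proves
the claim.

\textbf{Step (B).} The lemma is local. So we work near a point of $\cT$ whose
images under $v^i$ and $v^j$ are interior to cubes as in Step~(A). In both
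cubes replace $\cG$ by the union of equivalence classes found there. This
changes the limit densities by $O(\varepsilon)$ in $L^1$, so it suffices to
treat the modified sets.

Use the coordinates $c=b+ia$ and $c'=b+ja$. The origamis are the integral pairs
with $c\equiv c'\bmod(j-i)$. Form a cell by confining $c/r$ and $c'/r$ to two
small cubes, and $c$ and $c'$ to two compatible residue classes modulo a
multiple of $\ell(j-i)$. Take the cubes so small that the images of the cell
under $v^i$ and $v^j$ each lie in one $\delta$-cube. This is possible around
almost every point.

The origamis in a cell form a product set in $(c,c')$, on which $a\bmod\ell$ is
constant. Membership in the first modified set depends only on $c$, and
membership in the second only on $c'$. So the mean over the cell of the density
of the intersection is the product of the means of the two densities. Shrinking
the cells and applying the differentiation theorem gives the result.
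\end{proof}

\begin{proposition}\label{p.zero}
If all origamis in $\cG(b_0,U,A)$ are $\Sp$-arithmetic, then
$\varphi(\alpha,a,b_0)=0$ for almost every $(\alpha,a)\in\R_+\times A$.
\end{proposition}

\begin{proof}
The set $\cN$ is disjoint from every $\cG_j$. Hence
$1_\cN\leq(1-t\sum_{j=1}^k1_{\cG_j})^2$ for all $t\in\Q$. Put
$s_k=\sum_{j=1}^kF_\cG\circ v^j$. By Lemma~\ref{l.indep},
\[
\varphi\leq1-2ts_k+t^2(s_k+s_k^2)\qquad\text{almost everywhere.}
\]
Minimizing over $t$ gives $\varphi\leq1/(1+s_k)$. The map $v$ preserves the
finite measure on each part of $\cX/\Mod$ of bounded area. By Poincar\'e
recurrence, $s_k\to\infty$ almost everywhere on $\{F_\cG>0\}$. Thus
$\varphi F_\cG=0$, and Lemma~\ref{l.push} applies.
\end{proof}

\section{Arithmeticity for almost every origami}\label{s.proof}

We say that $\varphi$ \emph{vanishes on} $E\subset\hH^2$ if $\varphi=0$ almost
everywhere on $\R_+\times E$. We enlarge the set on which this is known in
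three stages.

\subsection{The set covered by an admissible surface}

\begin{lemma}\label{l.admissible}
If $(a_*,b)$ is admissible, then $\varphi$ vanishes on
$K\cdot(\widehat Y\times\{b\})$.
\end{lemma}

\begin{proof}
Take $A$ from Proposition~\ref{p.twist}. Let $K_b=\prod K_{p,b}$ be the
stabilizer of $b$ in $K$. For $a\in\hH$, let $\rho_p(a)$ be the Haar
probability of $\{k\in K_{p,b}:ka_p\in A_p\}$. By Proposition~\ref{p.zero} and
$K_b$-invariance, for almost every $\alpha$,
\[
0=\int_A\varphi(\alpha,a,b)\,da
=\int_{\hH}\varphi(\alpha,a,b)\prod_p\rho_p(a)\,da .
\]
The integral of $1-\rho_p$ is the measure of $H_p\setminus A_p$. So
$\sum_p(1-\rho_p(a))<\infty$ for almost every $a$.

Let $a\in K_b\widehat Y$, and assume that $c_p=\Omega(a_p,b)\neq0$ for all $p$,
which holds almost everywhere. By (O1), the orbit $K_{p,b}\,a_p$ contains a
non-empty open part of the affine hyperplane $\{\Omega(\cdot,b)=c_p\}$ of
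$Y\otimes\Q_p$. This hyperplane spans $Y\otimes\Q_p$, and $w_i(a_*)>0$. So no
$w_i$ vanishes identically on it. By Proposition~\ref{p.twist}(2) the orbit
meets the open set $A_p$, and hence $\rho_p(a)>0$.

The product $\prod\rho_p$ is thus positive almost everywhere on
$K_b\widehat Y$, and $\varphi(\alpha,a,b)=0$ almost everywhere there. Finally,
the measure on $\hH\times Kb$ is a multiple of the image of Haar measure under
$(k,a)\mapsto(ka,kb)$, and $\varphi$ is $K$-invariant.
\end{proof}

\subsection{The set covered by a Lagrangian}

We call $L\subset\bar H_\Q$ a \emph{horizontal Lagrangian} if it has dimension
$g$ and is spanned by the horizontal cores of an origami in $\cT$. We call $L$
\emph{arithmetic} if this origami can be chosen $\Sp$-arithmetic. Put
$T_L=\{x\in H:\bar x\in L\}$ and $\widehat T_L=T_L\otimes\widehat\Z$.

\begin{proposition}\label{p.lagrangian}
If $L$ is arithmetic, then $\varphi$ vanishes on $\hH\times K\widehat T_L$.
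\end{proposition}

We need a fact from linear algebra.

\begin{lemma}\label{l.padic}
Let $p$ be odd, and let $L,\Lambda$ be transverse Lagrangians of
$\bar H\otimes\Q_p$. The set of $b\in L\cap\bar H_p$ for which there is
$y\in(\Lambda+\Q_pb)\cap\bar H_p$ with $\Omega(y,b)=1$ is open and non-empty.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $L$ along $\Lambda$. The quadratic form
$y\mapsto\Omega(y,\pi y)$ has polar form $\Omega(y,(2\pi-1)z)$. Use the norm
defined by the unimodular lattice $\bar H_p$. Since $2\pi-1$ is an involution
and $p$ is odd, we have $\|2\pi-1\|\geq\|\pi\|$. So there is $y\in\bar H_p$
with $|\Omega(y,\pi y)|\geq\|\pi\|$. Then $b=\pi y/\Omega(y,\pi y)$ is integral
and belongs to the set.

For openness, let $y$ work for $b$, and write $\pi y=\lambda b$. If $b'$ is
close to $b$, then a unit multiple of $y+\lambda(b'-b)$ works for $b'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.lagrangian}]
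Write $T=T_L$. Let $(a,b)\in\hH\times\widehat T$ be such that
$\Omega(a_p,b_p)\ne0$ for all $p$, and $\bar b_p$ is primitive for all but
finitely many $p$. These two conditions are $K$-invariant and hold almost
everywhere in $\hH^2$. There are only countably many admissible surfaces. So,
by Lemma~\ref{l.admissible}, it suffices to find an admissible surface
$(c,b_2)$ and $k\in K$ with $kb=b_2$ and $ka\in\widehat Y$.

Let $S$ be a finite set of primes containing $2$, such that $K_p=\bG(\Z_p)$ and
$\bar b_p$ is primitive for all $p\notin S$. A subscript $S$ denotes the
product over $p\in S$. By (O1), the pair $(a_S,b_S)$ has an open neighbourhood
$\mathcal U\subset H_S^2$ with the following property:
\begin{equation}\label{e.U}
\text{for }(a',b')\in\mathcal U\text{ there is }k_S\in K_S\text{ with }
k_Sb_S=b'\text{ and }k_Sa_S\in\Q_S\,a' .
\end{equation}
Indeed, one first rescales $a'$ so as to match the values of $\Omega$.

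\textbf{Step (A): an $\Sp$-arithmetic surface in $\mathcal U$.} By
Remark~\ref{r.transverse} and a rational horizontal shear, there is an
$\Sp$-arithmetic surface $(a_0,b_0)$ with horizontal Lagrangian $L$ and a
transverse vertical Lagrangian $L'$. Let $T'$ be the preimage of $L'$ in $H$.
Then $H_\Q=T'_\Q+T_\Q$, so we can write $a_S=a_S'+t_S$ with
$a'_S\in T'\otimes\Q_S$ and $t_S\in T\otimes\Q_S$.

By weak approximation choose $a'\in T'_\Q$ close to $a_0$ over $\R$ and to
$a'_S$ over $\Q_S$. The periods $(a',b_0)$ vanish on $L'\cap\bar b_0^\perp$, so
this surface is $\Sp$-arithmetic by Proposition~\ref{p.stable}. Its horizontal
Lagrangian is still $L$.

Next choose $(t,b_1)\in T_\Q^2$ close to $(0,b_0)$ over $\R$ and to $(t_S,b_S)$
over $\Q_S$, and put $a_1=a'+t$. The periods $(a_1,b_1)$ vanish on
$L\cap(\bar a')^\perp$. Applying Proposition~\ref{p.stable} to $(a',b_0)$, we
obtain an $\Sp$-arithmetic rational surface $(a_1,b_1)\in\mathcal U$ with
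horizontal Lagrangian $L$.

\textbf{Step (B): the admissible surface.} By Remark~\ref{r.transverse} there
is $x\in\Q$ such that, for $c=a_1+xb_1$, the surface $(c,b_1)$ has a vertical
Lagrangian $\Lambda$ transverse to $L$. By Proposition~\ref{p.stable} and
vertical rescaling, $(c,b_2)$ is admissible, with the same $L$ and $\Lambda$,
for all $b_2\in T$ in an open cone around $b_1$. We choose $b_2$ in this cone
so that, for the corresponding $Y$,
\begin{enumerate}
\item $(c-xb_2,b_2)\in\mathcal U$;
\item for every $p\notin S$ there is $y_p\in Y_p$ with $\Omega(y_p,b_2)=1$.
\end{enumerate}
Condition (1) holds if $b_2$ is close to $b_1$ in $T\otimes\Z_S$. For all but
finitely many $p$, the lattice $\bar H_p$ is the direct sum of its
intersections with $L\otimes\Q_p$ and $\Lambda\otimes\Q_p$. At those primes (2)
holds whenever $\bar b_2$ is primitive at $p$. At the remaining primes outside
$S$, Lemma~\ref{l.padic} shows that (2) is a non-empty open condition. So we
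need a point of $T$ in an open cone which satisfies finitely many congruences
and has primitive image at all other primes. Such points have positive density,
because $\dim L\geq2$ and $\sum p^{-2}<\infty$.

\textbf{Step (C): the element $k$.} We have $c-xb_2\in Y_\Q$. So (1) and
\eqref{e.U} provide $k_S$. Let $p\notin S$. By (O2) we may assume that
$b_p=b_2$. Choose an $\Omega$-orthogonal decomposition
\[
H_p=\langle y_p,b_2\rangle\oplus E\oplus(R\otimes\Z_p),
\]
with $E$ unimodular of rank $2n$. The saturated submodule $Y_p$ contains the
first and last summands. It has corank $n$, so it contains a primitive vector
of $E$. Some element of $\Sp(E)\subset K_p$ therefore moves the $E$-component
of $a_p$ into $Y_p$. This element fixes $b_2$ and sends $a_p$ into $Y_p$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{l.all}
Every horizontal Lagrangian is arithmetic.
\end{lemma}

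\begin{proof}
By Corollary~\ref{c.seed} and Proposition~\ref{p.lagrangian}, $\varphi$
vanishes on $\hH\times Kb_0$ for some $b_0\in H$ with $\bar b_0\neq0$. Suppose
that an origami $(a_*,b)$ has a horizontal Lagrangian which is not arithmetic.
Then a horizontal family $\cG=\cG(b,U,\hH)$ is contained in $\cN$, so
$F_\cG\leq\varphi$. Apply Lemma~\ref{l.push} to the indicator function of
$\{\varphi=0\}$ and use $K$-invariance. We find that $\varphi>0$ almost
everywhere on $\R_+\times\hH\times Kb$. By invariance under the rotation
$(a,b)\mapsto(b,-a)$, the same holds on $\R_+\times Kb\times\hH$. But $\varphi$
vanishes on $Kb\times Kb_0$, which has positive measure by (O3). This is a
contradiction.
\end{proof}

The last lemma is a congruence version of the density of Lagrangian foliations,
cf.~\cite{Fo}.

\begin{lemma}\label{l.cover}
As $L$ runs over the horizontal Lagrangians, the sets $K\widehat T_L$ cover
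almost all of $\hH$.
\end{lemma}

\begin{proof}
Fix a residue class modulo $\ell$ in $H$. Among the origamis $(a,b)\in\cT$ with
$b$ in this class, choose one for which the span $L$ of the horizontal cores
has maximal dimension. Suppose that $\dim L<g$. Take $u\in H$ with
$\bar u\in L^\perp\setminus L$. For large $j$, the horizontal cylinders persist
and stay horizontal on the surface $(a,b+\ell u/(1+j\ell))$. Rescaling gives
the origami $(a,(1+j\ell)b+\ell u)$, whose imaginary part lies in the same
residue class. The span of its horizontal cores contains $L$ and the image of
this imaginary part, hence also $\bar u$. This contradicts maximality. So every
residue class meets $T_L$ for some horizontal Lagrangian $L$.

For almost every $b\in\hH$, all $\bar b_p$ are non-zero, and there is a finite
set $S$ outside which $\bar b_p$ is primitive and $K_p=\bG(\Z_p)$. By (O1), the
orbit $K_Sb_S$ contains a residue class, so it meets some $T_L$. By (O2), the
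orbit $K_pb_p$ meets $T_L\otimes\Z_p$ for every $p\notin S$. Thus
$b\in K\widehat T_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
By Proposition~\ref{p.lagrangian} and Lemma~\ref{l.all}, $\varphi$ vanishes on
$\hH\times K\widehat T_L$ for each of the countably many horizontal Lagrangians
$L$. By Lemma~\ref{l.cover}, $\varphi=0$ almost everywhere. This holds for
every sequence $r_k\to\infty$, and no mass escapes. So only $o(N^d)$ origamis
in $\cC$ with at most $N$ squares fail to be $\Sp$-arithmetic, while their
total number is asymptotic to a positive multiple of $N^d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMY} A. Avila, C. Matheus and J.-C. Yoccoz,
\emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups},
Math. Ann. 370 (2018), 785--809.

\bibitem{BDN} J. Bajpai, D. Dona and M. Nitsche,
\emph{Arithmetic monodromy in $\Sp(2n)$},
Groups Geom. Dyn. 20 (2026), 55--61; arXiv:2209.07402.

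\bibitem{B+} E. Bonnafoux, M. Kany, P. Kattler, C. Matheus, R. Ni\~no,
M. Sedano-Mendoza, F. Valdez and G. Weitze-Schmith\"usen,
\emph{Arithmeticity of the Kontsevich--Zorich monodromies of certain families
of square-tiled surfaces}, arXiv:2206.06595.

\bibitem{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf and A. Zorich,
\emph{Square-tiled surfaces of fixed combinatorial type: equidistribution,
counting, volumes of the ambient strata}, arXiv:1612.08374.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge, II},
Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{EO} A. Eskin and A. Okounkov,
\emph{Asymptotics of numbers of branched coverings of a torus and volumes of
moduli spaces of holomorphic differentials}, Invent. Math. 145 (2001), 59--103.

\bibitem{Fi} S. Filip, \emph{Translation surfaces: dynamics and Hodge theory},
EMS Surv. Math. Sci. 11 (2024), 63--151.

\bibitem{Fo} G. Forni, \emph{A geometric criterion for the nonuniform
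hyperbolicity of the Kontsevich--Zorich cocycle},
J. Mod. Dyn. 5 (2011), 355--395.

\bibitem{FM} G. Forni and C. Matheus, \emph{Introduction to Teichm\"uller
theory and its applications to dynamics of interval exchange transformations,
flows on surfaces and billiards}, J. Mod. Dyn. 8 (2014), 271--436.

\bibitem{GS} X. Gong and A. Sanchez, \emph{An arithmetic Kontsevich--Zorich
monodromy of a symmetric origami in genus 4},
New York J. Math. 29 (2023), 1413--1424.

\bibitem{GR} R. Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups:
proof of the Zorich conjecture}, Invent. Math. 215 (2019), 741--778.

\bibitem{HL} P. Hubert and S. Leli\`evre,
\emph{Prime arithmetic Teichm\"uller discs in $\cH(2)$},
Israel J. Math. 151 (2006), 281--321.

\bibitem{HM} P. Hubert and C. Matheus,
\emph{An origami of genus 3 with arithmetic Kontsevich--Zorich monodromy},
Math. Proc. Cambridge Philos. Soc. 169 (2020), 19--30.

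\bibitem{KM} M. Kany and C. Matheus, \emph{Arithmeticity of the
Kontsevich--Zorich monodromies of certain families of square-tiled surfaces II},
arXiv:2301.06894.

\bibitem{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the
moduli spaces of Abelian differentials with prescribed singularities},
Invent. Math. 153 (2003), 631--678.

\bibitem{No} M. V. Nori, \emph{On subgroups of $\GL_n(\mathbb F_p)$},
Invent. Math. 88 (1987), 257--275.

\bibitem{Sa} P. Sarnak, \emph{Notes on thin matrix groups}, in: Thin groups and
superstrong approximation, MSRI Publ. 61, Cambridge Univ. Press, 2014, 343--362.

\bibitem{SV} S. Singh and T. N. Venkataramana,
\emph{Arithmeticity of certain symplectic hypergeometric groups},
Duke Math. J. 163 (2014), 591--617.

\end{thebibliography}

\end{document}
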